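\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title[Levi flats and minimal sets in $\CP_2$]{Non existence of Levi flat hypersurfaces and of exceptional minimal sets in the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first study a holomorphic foliation $\F$ on a compact K\"ahler surface having a leaf which does not accumulate at the singular set, and we prove that its normal bundle satisfies $c_1(N_\F)^2\leq0$. In particular, the foliations of $\CP_2$ have no exceptional minimal sets. The proof uses a solution of the vortex equation which is asymptotic to the transverse Poincar\'e metric. We show then that a compact Levi flat hypersurface of class $C^{1,1}$ in $\CP_2$ would be of class $C^\infty$ and would contain an exceptional minimal set. It follows that there are no compact Levi flat hypersurfaces of class $C^{1,1}$ in $\CP_n$, $n\geq2$, which proves Cerveau's conjecture.
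\end{abstract}
\maketitle

\section{Introduction}

A real hypersurface $L$ of class $C^2$ in a complex manifold is called Levi flat when its Levi form is identically zero. This amounts to saying that $L$ is foliated by complex hypersurfaces, a condition which also makes sense with less regularity. Compact examples are found in complex tori and in flat $\CP_1$-bundles with real holonomy.

The study of these hypersurfaces in projective spaces comes from a question of Camacho, Lins Neto and Sad \cite{CLS}: does the closure of each leaf of a holomorphic foliation of $\CP_2$ contain a singular point? A leaf for which this fails has in its closure a minimal compact invariant set without singular points, called an exceptional minimal set. Bonatti, Langevin and Moussu \cite{BLM} found hyperbolic holonomy in any such set, and Cerveau \cite{Cerveau} showed that either the corresponding holonomy group is abelian and linearizable, or the set is a real analytic Levi flat hypersurface. The assertion that $\CP_n$, $n\geq2$, contains no smooth compact Levi flat hypersurface is known as Cerveau's conjecture.

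For $n\geq3$, Lins Neto \cite{LN} excluded both exceptional minimal sets and real analytic Levi flat hypersurfaces. The smooth case is due to Siu \cite{Siu}, and the regularity was lowered in \cite{CaoShaw}, \cite{IM}. Adachi and Brinkschulte \cite{ABr} proved Brunella's conjecture \cite{Brunella} that, on a compact manifold of dimension at least $3$, all the leaves of a codimension one foliation with ample normal bundle accumulate at the singular set.

For $n=2$ both problems remained open, even for real analytic hypersurfaces; the proofs which have been proposed are regarded as incomplete (see the survey \cite{Shafikov}). By means of their deformation theory, de Bartolomeis and Iordan \cite{dBI} proved that $\CP_2$ contains no Levi flat hypersurface of class $C^2$ which is transversally parallelizable, i.e.\ whose foliation is defined by a closed $1$-form. Real analytic hypersurfaces with a transversely affine foliation were treated by Canales Gonz\'alez \cite{Canales} and by Adachi and Biard \cite{ABi}. Recently Corr\^ea and Reis \cite{CR} excluded exceptional minimal sets for the Jouanolou foliations and their small perturbations.

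In this paper we solve the two problems. The results are the following.

In Section 2 we consider a holomorphic foliation $\F$ on a compact K\"ahler surface. We prove that \emph{if $\F$ has a nonempty compact invariant set $K$ without singular points, then $c_1(N_\F)^2\leq0$} (Theorem \ref{inequality}). Nothing is assumed about the regularity of $K$ or the type of the singularities. Hence \emph{every leaf of a holomorphic foliation of $\CP_2$ accumulates at a singular point} (Corollary \ref{minimal}). We construct on the complement of $K$ a metric on $N_\F$ which solves a vortex equation. Near $K$, the transverse Poincar\'e metrics of the flow boxes are exact local solutions, and the logarithms of their ratios are integrable for the hyperbolic area. Because of this integrability, $K$ does not contribute to the Chern--Weil integral.

Several ingredients of this argument have known sources. The equation, and its use for inequalities between Chern numbers, go back to Hitchin \cite{Hitchin} and Simpson \cite{Simpson}. Lemma \ref{pointwise} contains the computation of Demailly \cite{Demailly} on which Touzet \cite{Touzet} based his construction of transverse hyperbolic metrics. Brunella \cite{Brunella} glued transverse Poincar\'e metrics along an invariant real hypersurface in order to study the convexity of its complement. We also use Bott's vanishing argument \cite{BB} and charts of bounded geometry in the manner of Cheng and Yau \cite{CY}.

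In Section 3 we prove that a compact Levi flat hypersurface of class $C^{1,1}$ in $\CP_2$ is of class $C^\infty$ (Proposition \ref{smooth}), and that the slope of its leaves has rational Taylor series (Proposition \ref{rational}). The idea of passing from a formal to a holomorphic extension of the Levi foliation was suggested in \cite{Brunella}; we do it by applying the maximum principle to Hankel determinants. We conclude that \emph{there are no compact Levi flat hypersurfaces of class $C^{1,1}$, in particular of class $C^2$, in $\CP_n$, $n\geq2$} (Theorem \ref{main}). Thus the theorem of \cite{dBI} holds without any hypothesis on the transverse structure.

\section{Compact invariant sets of foliations on K\"ahler surfaces}

\subsection{The Poincar\'e metric near a closed set}

\begin{notation}
We denote by $\D_r$ the disc $\{|w|<r\}$, by $\D$ the unit disc and by $dA$ the Lebesgue measure of $\C$. For a bounded open set $W\subset\C$, $\lambda_W|dw|^2$ is the complete hyperbolic metric of the components of $W$, normalized by
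\begin{equation}\label{Liouville}
(\log\lambda_W)_{w\overline w}=\lambda_W .
\end{equation}
So $\lambda_\D=2(1-|w|^2)^{-2}$, and $\lambda_W$ decreases when $W$ increases. Given a relatively closed set $E\subset\D$, we set $\lambda=\lambda_{\D\setminus E}$. For $w\in\D\setminus E$ we choose a universal covering $\pi_w$, defined on $\D$, of the component of $\D\setminus E$ containing $w$, with $\pi_w(0)=w$.
\end{notation}

By the Schwarz lemma, if $w$ and $\zeta$ stay in compact subsets of $\D$, then so does $\pi_w(\zeta)$, and the derivatives of $\pi_w$ at $\zeta$ are uniformly bounded. For $r<1$ and $G\geq0$ measurable on $\D\setminus E$ we have
\begin{equation}\label{average}
\int_{\D\setminus E}\Big(\int_{\D_r}(G\circ\pi_w)\lambda_\D\,dA\Big)\lambda(w)\,dA(w)
=\Big(\int_{\D_r}\lambda_\D\,dA\Big)\int_{\D\setminus E}G\lambda\,dA .
\end{equation}
Indeed, the inner integral is $\int k(w,w')G(w')\lambda(w')dA(w')$, where $k(w,w')$ is the number of geodesic arcs from $w$ to $w'$ shorter than the hyperbolic radius of $\D_r$, and $k$ is symmetric.

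\begin{lemma}\label{comparison}
Let $h:\D\to\D$ be holomorphic and injective, $E'\subset\D$ relatively closed and $E=h^{-1}(E')$. Set
\[
v=\log\lambda-\log\big(|h'|^2\,\lambda_{\D\setminus E'}\circ h\big)\ \text{ on }\D\setminus E,\qquad v=0\ \text{ on }E .
\]
Then, for every $r<1$ and $k\in\mathbb N$:

i) $v$ is nonnegative and continuous on $\D$;

ii) $\int_{\D_r\setminus E}v\lambda\,dA<\infty$;

iii) $\|v\circ\pi_w\|_{C^k(\D_r)}\leq C_{k,r}\,v(w)$ for every $w\in\D_r\setminus E$.
\end{lemma}

\begin{proof}
i) The Schwarz lemma gives $v\geq0$. Let $w_j\in\D\setminus E$ tend to $a\in E$, and let $p_j:\D\to\D\setminus E'$ be the universal covering of a component, with $p_j(0)=h(w_j)$. The maps $p_j$ omit $h(a)$ and $p_j(0)\to h(a)$, so $p_j\to h(a)$ locally uniformly, by the theorems of Montel and Hurwitz. Given $r<1$, for large $j$ the map $h^{-1}\circ p_j$ sends $\D_r$ into $\D\setminus E$, and the Schwarz lemma gives $v(w_j)\leq-2\log r$. So $v(w_j)\to0$.

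ii) By (\ref{Liouville}),
\begin{equation}\label{eq v}
v_{w\overline w}=\lambda(1-e^{-v})\geq0\quad\text{on }\D\setminus E .
\end{equation}
The submean inequality at the points of $E$ is trivial, so $v$ is subharmonic on $\D$ and its Laplacian has finite mass on $\D_r$. Since $v$ is bounded on $\D_r$, we have there $1-e^{-v}\geq cv$ with $c>0$, and ii) follows.

iii) By (\ref{eq v}), the function $V=v\circ\pi_w\geq0$ satisfies on $\D$ the equation $V_{\zeta\overline\zeta}=\lambda_\D\,\kappa(V)V$, where $\kappa(x)=(1-e^{-x})/x\in(0,1]$. By Harnack's inequality, $V\leq CV(0)=Cv(w)$ on each compact subset of $\D$. As $v$ is bounded on $\D_r$, interior elliptic estimates bound all the derivatives of $V$, hence of $\kappa(V)$, on compact sets, uniformly in $w$. The Schauder estimates for the same equation, regarded as a linear one, give iii).
\end{proof}

\begin{lemma}\label{area}
Suppose that $0\in E$ and that $E$ has no isolated points. If $W$ is a component of $\D\setminus E$ which meets $\D_{1/2}$, then $\int_{W\cap\D_{1/2}}\lambda\,dA=\infty$.
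\end{lemma}

\begin{proof}
Suppose first that $\D_{1/2}\setminus W$ has positive measure and fix $w_0\in W\cap\D_{1/2}$. For a set of directions of positive measure, the ray from $w_0$ leaves $W$ for the first time at a point $a\in E\cap\D_{1/2}$. Near $a$ we have
\[
\lambda\geq\lambda_{\D\setminus\{a\}}\geq c\,|w-a|^{-2}(\log|w-a|)^{-2},
\]
which is not integrable on the segment $[w_0,a]$. We conclude by using polar coordinates centered at $w_0$.

Suppose now that $W$ has full measure in $\D_{1/2}$. For any $m$ choose a set $S\subset E\cap\D_{1/8}$ of $m$ points. In the sense of distributions,
$(\log\lambda_{\D\setminus S})_{w\overline w}=\lambda_{\D\setminus S}-\pi\sum_{a\in S}\delta_a$.
Let $\chi\in C_c^\infty(\D_{1/2})$, $0\leq\chi\leq1$, $\chi=1$ on $\D_{1/4}$. Then
\[
\int_{W\cap\D_{1/2}}\lambda\,dA\geq\int\chi\lambda_{\D\setminus S}\,dA=\pi m+\int\chi_{w\overline w}\log\lambda_{\D\setminus S}\,dA .
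\]
On the support of $\chi_{w\overline w}$ we have $\lambda_\D\leq\lambda_{\D\setminus S}\leq\lambda_{\D\setminus\overline{\D}_{1/8}}$, so the last integral is bounded independently of $m$.
\end{proof}

\subsection{A complete K\"ahler metric on the complement of an invariant set}

Let $(M,\omega_M)$ be a compact connected K\"ahler surface. A holomorphic foliation $\F$ on $M$ is given by local holomorphic $1$-forms $\theta_\alpha$ with isolated zeros, such that $\theta_\alpha=g_{\alpha\beta}\theta_\beta$ with $g_{\alpha\beta}$ holomorphic and nowhere zero. The cocycle $(g_{\alpha\beta})$ defines the normal bundle $N_\F$, and the zeros of the $\theta_\alpha$ form the finite set $\Sing\F$. A subset of $M\setminus\Sing\F$ is invariant if it is a union of leaves.

\begin{definition}
A weight $\varphi$ on an open subset of $M$ assigns to each local generator $\theta_\alpha$ a smooth real function $\varphi_\alpha$, with $\varphi_\beta=\varphi_\alpha+\log|g_{\alpha\beta}|^2$. It defines the global real $(1,1)$-forms
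\[
\eta_\varphi=ie^{\varphi_\alpha}\theta_\alpha\wedge\overline\theta_\alpha,\qquad
\rho_\varphi=\ddb\varphi_\alpha,\qquad F_\varphi=\rho_\varphi-\eta_\varphi .
\]
\end{definition}

In this subsection and in the next one, $K\subset M\setminus\Sing\F$ is a nonempty compact invariant set and $\Omega=M\setminus K$. A \emph{box} is an open set $B$ with holomorphic coordinates $(z,w):B\to\D^2$, onto and centered at a point of $K$, in which $dw$ generates $\F$. We put $B(r)=\D_r^2$. We have $K\cap B=\D\times E$ with $0\in E$, and we assume:
\begin{equation}\label{H}
\Omega\neq\emptyset\text{ and the sets }E\text{ have no isolated points.}
\end{equation}
In a box, weights will always be written for the generator $dw$. By (\ref{Liouville}), the weight $\varphi_B=\log\lambda(w)$ on $B\setminus K$ satisfies $F_{\varphi_B}=0$.

Cover $K$ by finitely many boxes $B_l$, $l\geq1$, and take a partition of unity $(\chi_l)_{l\geq0}$ on $M$ subordinate to $\Omega,B_1,B_2,\dots$ With an arbitrary weight $\varphi_M$ on $M$, define on $\Omega$
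\[
\varphi_0=\chi_0\varphi_M+\sum_{l\geq1}\chi_l\varphi_{B_l},
\]
and denote by $\eta_0,\rho_0,F_0$ the associated forms.

Each point of $K$ is the center of a box $B$ so small that $\chi_0=0$ on $B$ and that, whenever $B$ meets the support of $\chi_l$, we have $B\subset B_l$ and the transverse coordinate of $B_l$ is an injective function of $w$. We fix finitely many such boxes, called \emph{distinguished}, such that the sets $B(1/2)$ cover $K$. In a distinguished box
\[
\varphi_0=\log\lambda+v,\qquad v=-\sum\chi_l\,v_l(w),
\]
where the functions $v_l$ are as in Lemma \ref{comparison}. Put $\ee=\sum v_l$. This function is continuous on $\D$, it vanishes on $E$, and $\int_{\D_r\setminus E}\ee\lambda\,dA<\infty$ for $r<1$. Consider the local biholomorphisms
\[
\Pi_w:\D^2\to B\setminus K,\qquad\Pi_w(z,\zeta)=(z,\pi_w(\zeta)).
\]
For $w\in\D_r\setminus E$, the pull-backs by $\Pi_w$ of a smooth function or form on $B$ have uniformly bounded derivatives on $\D_r^2$. So Lemma \ref{comparison} iii) gives
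\begin{equation}\label{small}
\|v\circ\Pi_w\|_{C^k(\D_r^2)}\leq C_{k,r}\,\ee(w),\qquad w\in\D_r\setminus E .
\end{equation}

\begin{lemma}\label{metric}
For a large constant $C_0$, $\omega=C_0\omega_M+\rho_0$ is a complete K\"ahler metric on $\Omega$ with the following properties.

i) For each distinguished box and each $r<1$, the metrics $\Pi_w^*\omega$, $w\in\D_r\setminus E$, are uniformly equivalent to the Euclidean metric on $\D_r^2$ and have there uniformly bounded derivatives of every order. In particular $\omega$ is equivalent to $|dz|^2+\lambda|dw|^2$ on $B(r)\setminus K$.

ii) Every component of $\Omega$ has infinite volume.

iii) Define $q$ and $f$ by $\eta_0\wedge\omega=q\,\omega^2$ and $F_0\wedge\omega=f\,\omega^2$. Then $q$ is nonnegative and bounded, and it has a positive lower bound outside any neighborhood of $\Sing\F$. The function $f$ tends to $0$ at $K$ and belongs to $L^1(\Omega,\omega^2)$.
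\end{lemma}

\begin{proof}
In a distinguished box
\[
\Pi_w^*(\omega_M+\rho_0)=\big(\Pi_w^*\omega_M+i\lambda_\D\,d\zeta\wedge d\overline\zeta\big)+\ddb(v\circ\Pi_w).
\]
The first term has the properties stated in i), and by (\ref{small}) the second is small when $\ee(w)$ is small. So $\omega_M+\rho_0>0$ near $K$, and $\omega>0$ on $\Omega$ for $C_0\geq1$ large. We also obtain i) for those $w$ for which $\ee(w)$ is small. The other $w\in\D_r$ lie in a compact subset of $\D\setminus E$. For them the $\Pi_w$ belong to a compact family of local biholomorphisms into $\Omega$, and i) is clear.

By i), $\omega\geq c\,\omega_M$. Hence a path of finite length leaving every compact subset of $\Omega$ would converge to a point of $K$. Its projection on the $w$-axis of a distinguished box would reach $E$ with finite hyperbolic length, which is impossible. So $\omega$ is complete.

A component of $\Omega$ has a boundary point in $K$. Therefore it contains a set $\D\times W$ in some distinguished box, with $W$ as in Lemma \ref{area}. This gives ii).

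In a distinguished box we have
\[
\eta_0=ie^v\lambda\,dw\wedge d\overline w,\qquad F_0=\ddb v+i(1-e^v)\lambda\,dw\wedge d\overline w .
\]
So $q$ lies between two positive constants on $B(1/2)\setminus K$, and
\begin{equation}\label{f small}
\|q\circ\Pi_w\|_{C^k(\D_r^2)}\leq C_{k,r},\qquad\|f\circ\Pi_w\|_{C^k(\D_r^2)}\leq C_{k,r}\,\ee(w)
\end{equation}
for $w\in\D_r\setminus E$. The complement of the union of the sets $B(1/2)$ is compact in $\Omega$ and $q$ vanishes only on $\Sing\F$, so iii) follows.
\end{proof}

\subsection{The vortex equation}

From now on, norms and integrability on $\Omega$ refer to $\omega$. We define $\Delta$ by $\ddb u\wedge\omega=(\Delta u)\,\omega^2$. As $\omega$ is K\"ahler, $\Delta$ is a positive constant multiple of $-d^*d$. For the elliptic estimates used below see \cite{GT}.

\begin{proposition}\label{vortex}
There exists a weight $\varphi$ on $\Omega$ such that
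\begin{equation}\label{primitive}
F_\varphi\wedge\omega=0
\end{equation}
and such that, in each distinguished box, the function $V=\varphi-\log\lambda$ satisfies:

i) the functions $V\circ\Pi_w$, $w\in\D_{1/2}\setminus E$, are bounded in $C^2(\D_{1/2}^2)$;

ii) $|dV|$ is integrable on $B(1/2)\setminus K$.
\end{proposition}

\begin{proof}
For $\varphi=\varphi_0+u$, the equation (\ref{primitive}) becomes
\begin{equation}\label{PDE}
\Delta u+q+f=qe^u .
\end{equation}
Let $(\Omega_j)$ be an exhaustion of $\Omega$ by relatively compact open sets with smooth boundary.

\emph{Step 1. There is a bounded supersolution $u_+\geq0$.}

Choose $s\in C_c^\infty(\Omega)$ with $\Delta s+q+f\leq0$ near the finite set $\Sing\F$. Elsewhere $\Delta s+q+f$ is bounded and $q$ has a positive lower bound. So for $C$ large, $u_+=s+C$ is nonnegative and satisfies $\Delta u_++q+f\leq qe^{u_+}$.

\emph{Step 2. There is a bounded subsolution $u_-\leq0$.}

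By Lemma \ref{metric} iii) there exist $c>0$ and $\xi\in C_c^\infty(\Omega)$, $\xi\geq0$, with $\xi+q+f\geq2c$ on $\Omega$. For $\varepsilon>0$ let $s_\varepsilon=(\varepsilon-\Delta)^{-1}\xi\in L^2(\Omega)$. This function is the increasing limit of the solutions of the corresponding Dirichlet problems on $\Omega_j$. By the maximum principle applied to these solutions, $0\leq\varepsilon s_\varepsilon\leq\max\xi$ and $s_\varepsilon$ is bounded by its maximum on the support of $\xi$.

By the spectral theorem, as $\varepsilon\to0$, $\varepsilon s_\varepsilon$ converges in $L^2$ to the orthogonal projection of $\xi$ on $\ker\Delta$. The elements of this kernel are locally constant, hence zero by Lemma \ref{metric} ii). Moreover $\Delta(\varepsilon s_\varepsilon)=\varepsilon(\varepsilon s_\varepsilon-\xi)\to0$ uniformly. By interior estimates $\varepsilon s_\varepsilon\to0$ uniformly on the support of $\xi$, hence on $\Omega$. Fix $\varepsilon$ such that $\varepsilon s_\varepsilon\leq c$ and set $u_-=-s_\varepsilon-C$. Since $q$ is bounded, for $C$ large we have
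\[
\Delta u_-+q+f=\xi-\varepsilon s_\varepsilon+q+f\geq c\geq qe^{u_-}.
\]

\emph{Step 3. There is a bounded integrable solution $u$.}

The method of sub- and supersolutions gives a solution $u_j\in C^\infty(\overline\Omega_j)$ of (\ref{PDE}) with $u_j=0$ on $\partial\Omega_j$ and $u_-\leq u_j\leq u_+$. Multiply the equation $q(e^{u_j}-1)=\Delta u_j+f$ by $u_j(u_j^2+\varepsilon)^{-1/2}$ and integrate. The contribution of $\Delta u_j$ is nonpositive, by integration by parts. Letting $\varepsilon\to0$ we obtain
\[
\int_{\Omega_j}q\,|e^{u_j}-1|\,\omega^2\leq\int_\Omega|f|\,\omega^2<\infty .
\]
A subsequence of $(u_j)$ converges in $C^\infty_{loc}$ to a bounded solution $u$ of (\ref{PDE}) on $\Omega$. By Fatou's lemma $q|e^u-1|$ is integrable. Since $u$ is bounded and $q$ has a positive lower bound outside a compact subset of $\Omega$, we have $u\in L^1(\Omega)$.

\emph{Step 4. Estimates of the derivatives.}

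We have $V=v+u$, and $v$ satisfies i) and ii) by (\ref{small}). Pull back (\ref{PDE}) by $\Pi_w$, $|w|<1/2$. By Lemma \ref{metric} i) and (\ref{f small}), we obtain on $\D_{3/4}^2$ uniformly elliptic equations whose coefficients have uniformly bounded derivatives. As $u$ is bounded, interior estimates give i).

Write now (\ref{PDE}) as $\Delta u-\widetilde q\,u=-f$, where $\widetilde q=q(e^u-1)/u$ is bounded. The interior gradient estimate for this linear equation and (\ref{f small}) give
\[
|du|(z,w)\leq C\Big(\int_{\D_{3/4}^2}|u\circ\Pi_w|\,dA\,dA+\ee(w)\Big),\qquad(z,w)\in B(1/2)\setminus K .
\]
Here $\pi_w(\D_{3/4})\subset\D_{10/11}$. We integrate this inequality and apply (\ref{average}) to the function $G(w')=\int_{\D_{3/4}}|u(\cdot,w')|\,dA$ for $|w'|<10/11$, $G=0$ elsewhere. It follows that
\[
\int_{B(1/2)\setminus K}|du|\,\omega^2\leq C\int_{B(10/11)\setminus K}|u|\,\omega^2+C\int_{\D_{1/2}\setminus E}\ee\lambda\,dA<\infty .\qedhere
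\]
\end{proof}

\subsection{Self-intersection of the normal bundle}

\begin{lemma}\label{pointwise}
Let $\varphi$ be a weight such that $F_\varphi\wedge\omega=0$ for a positive definite $(1,1)$-form $\omega$. Then $\rho_\varphi^2\leq2\,\ddb\eta_\varphi$.
\end{lemma}

\begin{proof}
We omit the index $\varphi$. Near a regular point $\eta=ie^\varphi dw\wedge d\overline w$, so
\[
\ddb\eta=\rho\wedge\eta+i\partial\varphi\wedge\overline\partial\varphi\wedge\eta\geq\rho\wedge\eta .
\]
By continuity $\ddb\eta\geq\rho\wedge\eta$ also at the singular points. The two eigenvalues of $F$ with respect to $\omega$ are opposite, so $F^2\leq0$. Since $\eta^2=0$, we have $\rho^2=F^2+2\rho\wedge\eta$, and the lemma follows.
\end{proof}

A connection of type $(1,0)$ on $N_\F$ is a system $a=(a_\alpha)$ of smooth $(1,0)$-forms with $a_\beta=a_\alpha+dg_{\alpha\beta}/g_{\alpha\beta}$. Its curvature $da$ is a global $2$-form and, if $a$ is defined on $M$, $\frac{i}{2\pi}da$ represents $c_1(N_\F)$. We say that $a$ is a \emph{Bott connection} on an open subset of $M\setminus\Sing\F$ if, for the local generators of the form $dw$, the form $a$ is a multiple of $dw$. Two such generators differ by a function of $w$, so the condition does not depend on the choice of $w$. If $a,a'$ are Bott connections, then $da$, $da'$ and $a-a'$ are divisible by $dw$, hence
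\begin{equation}\label{Bott}
(da)^2=0,\qquad(a-a')\wedge(da+da')=0 .
\end{equation}

\begin{theorem}\label{inequality}
Let $\F$ be a holomorphic foliation on a compact connected K\"ahler surface $M$. If there exists a nonempty compact invariant set $K\subset M\setminus\Sing\F$, then $c_1(N_\F)^2\leq0$.
\end{theorem}

\begin{proof}
By Zorn's lemma we may suppose that $K$ is minimal. A partition of unity gives a connection $a^0$ of type $(1,0)$ on $M$ which is a Bott connection near $K$. If $K=M$, then $c_1(N_\F)^2=0$ by (\ref{Bott}).

Suppose that one of the transversal sets $E$ has an isolated point. The union of the isolated plaques is invariant and open in $K$, so it equals $K$ by minimality. Then $K$ is a smooth compact curve whose normal bundle is $N_\F|_K$. The connection $a^0$ is flat along $K$, so $K\cdot K=c_1(N_\F)\cdot K=0$. The class of $K$ is nonzero because $M$ is K\"ahler, and the Hodge index theorem gives $c_1(N_\F)^2\leq0$.

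So we may assume (\ref{H}). Let $\varphi$ be the weight of Proposition \ref{vortex}, $\rho=\rho_\varphi$ and $\eta=\eta_\varphi$. As $\omega$ is complete, there exist $\vartheta_j\in C_c^\infty(\Omega)$, $0\leq\vartheta_j\leq1$, equal to $1$ on any given compact set for large $j$, with $\sup|d\vartheta_j|\to0$. By Stokes' formula,
\begin{equation}\label{Stokes}
\int_\Omega\vartheta_j\,d\tau\to0\quad\text{for every smooth integrable $3$-form }\tau .
\end{equation}

\emph{Step 1. $\int_\Omega\vartheta_j\,\ddb\eta\to0$.}

In a distinguished box $\eta=ie^V\lambda(w)\,dw\wedge d\overline w$ is bounded on $B(1/2)\setminus K$, and $\overline\partial\eta=\overline\partial V\wedge\eta$. So $\overline\partial\eta$ is integrable on $\Omega$, and we apply (\ref{Stokes}) to $\tau=i\overline\partial\eta$.

\emph{Step 2. $\int_\Omega\vartheta_j\,\rho^2\to4\pi^2c_1(N_\F)^2$.}

The forms $\partial\varphi_\alpha$ define a connection $a$ on $\Omega$ with $da=i\rho$. Let $P$ be a smooth endomorphism of $T^{1,0}M$ which is, near $K$, a projection onto the tangent line of $\F$. Define on $\Omega$
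\[
b=(a-a^0)\circ P,\qquad a'=a-b .
\]
Near $K$, in a distinguished box, we have $dw\circ P=0$. Since $\lambda$ depends only on $w$, it follows that
\[
b=V_z\;dz\circ P .
\]
So $a'(\partial/\partial z)=0$, i.e.\ $a'$ is a Bott connection near $K$. The form $dz\circ P$ is smooth across $K$ and $\omega\geq c\,\omega_M$, so this form and its differential are bounded on $B(1/2)\setminus K$. We also have $V_z\circ\Pi_w=(V\circ\Pi_w)_z$. Therefore Proposition \ref{vortex} shows that $b$ is integrable on $\Omega$ and that $db$ is bounded. It also shows that $\rho$, which equals $i\lambda\,dw\wedge d\overline w+\ddb V$ in the box, is bounded.

Now $(da)^2-(da^0)^2=d\tau$, where
\[
\tau=(a'-a^0)\wedge(da'+da^0)+b\wedge(2\,da-db).
\]
By (\ref{Bott}), the first term of $\tau$ and the form $(da^0)^2$ vanish near $K$, so they have compact support in $\Omega$. The second term of $\tau$ is integrable. From (\ref{Stokes}) we obtain
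\[
\int_\Omega\vartheta_j\,\rho^2=-\int_\Omega\vartheta_j\,(da)^2\longrightarrow-\int_M(da^0)^2=4\pi^2c_1(N_\F)^2 .
\]

Finally, Lemma \ref{pointwise} gives $\int_\Omega\vartheta_j\rho^2\leq2\int_\Omega\vartheta_j\,\ddb\eta$, and the theorem follows from the two steps.
\end{proof}

\begin{remark}
The inequality is optimal. The horizontal foliation of a flat $\CP_1$-bundle over a compact curve, with holonomy in $PSL_2(\mathbb R)$, leaves invariant a Levi flat hypersurface and has $c_1(N_\F)^2=0$.
\end{remark}

\begin{corollary}\label{minimal}
Let $\F$ be a holomorphic foliation of $\CP_2$ or, more generally, a holomorphic foliation with ample normal bundle on a compact connected complex surface. Then the closure of every leaf of $\F$ meets $\Sing\F$.
\end{corollary}

\begin{proof}
A foliation of degree $d\geq0$ on $\CP_2$ has normal bundle $\mathcal O(d+2)$. If $N_\F$ is ample, the surface is projective and $c_1(N_\F)^2>0$. A leaf closure disjoint from $\Sing\F$ would be a compact invariant set, in contradiction with Theorem \ref{inequality}.
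\end{proof}

\section{Levi flat hypersurfaces in projective spaces}

The foliation of a real analytic Levi flat hypersurface of $\CP_2$ extends to a holomorphic foliation of $\CP_2$ without singular points on the hypersurface \cite{LN}, so Corollary \ref{minimal} already settles this case. In this section we treat hypersurfaces of finite regularity.

\subsection{Regularity of Levi flat hypersurfaces in $\CP_2$}

\begin{definition}
A real hypersurface $L$ of class $C^{1,1}$, without boundary, in a complex manifold of dimension $n$ is Levi flat if near each of its points there are holomorphic coordinates $(z,w)\in\C^{n-1}\times\C$ in which $L$ is the image of a topological embedding $(z,t)\mapsto(z,\psi(z,t))$, where $t$ is real and $\psi$ is holomorphic in $z$.
\end{definition}

We will often use the following consequence of Cauchy's formula: if a function of $(z,t)$ is holomorphic in $z$ and has continuous $t$-derivatives up to order $k$, then this function and all its $z$-derivatives are of class $C^k$. The next lemma is a version of the theorem of Barrett and Forn\ae ss \cite{BF}.

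\begin{lemma}\label{charts}
After a rotation of $w$ and a change of the parameter $t$, $\psi$ is of class $C^1$, $\operatorname{Re}\psi_t>0$, $|\psi_t(0,t)|=1$, and $\psi_{zt}/\psi_t$ is locally Lipschitz.
\end{lemma}

\begin{proof}
The map $z$ is a submersion on $L$. So after a rotation of $w$, $L$ has a local equation $\operatorname{Im}w=H(z,x)$, where $x=\operatorname{Re}w$ and $H\in C^{1,1}$. Take for $t$ the arc length on the curve $L\cap\{z=0\}$, increasing with $x$. The graphs $w=\psi(\cdot,t)$ are disjoint, so for $t\neq t'$ the quotient $(\psi(z,t')-\psi(z,t))/(t'-t)$ has positive real part. Let $\ell(z,t,t')$ be its logarithm, which is holomorphic in $z$.

The function $\operatorname{Im}\ell$ is the angle of a chord of the graph of $H(z,\cdot)$. So it extends continuously to $t'=t$, with value $\arctan H_x(z,\operatorname{Re}\psi(z,t))$. The function $\operatorname{Re}\ell(0,t,t')$ extends continuously by $0$. By the Borel--Carath\'eodory inequality, $\ell$ extends continuously to $t'=t$. Thus $\psi_t=e^{\ell(z,t,t)}$ exists and is continuous, and $\psi\in C^1$. It follows that $\arg\psi_t=\arctan H_x(z,\operatorname{Re}\psi)$ is Lipschitz. This function is pluriharmonic in $z$, so $\psi_{zt}/\psi_t=2i\,\partial_z\arg\psi_t$ is locally Lipschitz too.
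\end{proof}

Let now $L$ be a compact Levi flat hypersurface of class $C^{1,1}$ in $\CP_2$. We apply Lemma \ref{charts} in affine coordinates $(z,w)$ obtained from the standard ones by unitary transformations of $\C^3$. For the Fubini--Study metric, let $\mu$ be the length of the vector $\partial_z+\psi_z\partial_w$, which is tangent to the leaf. Let $\nu$ be the length of the component of $\psi_t\partial_w$ normal to the leaf. We have
\[
\mu^2\nu^2=\frac{|\psi_t|^2}{(1+|z|^2+|\psi|^2)^3},\qquad
\nu^2=\frac{|\psi_t|^2}{(1+|z|^2+|\psi|^2)(1+|\psi_z|^2+|\psi-z\psi_z|^2)} .
\]
These functions are continuous together with all their derivatives in $z,\overline z$, and
\begin{equation}\label{positivity}
-\log(\mu\nu)\ \text{ and }\ -\log\nu\ \text{ are strictly subharmonic in }z .
\end{equation}

After multiplying $z$ and $t$ by constants, we obtain finitely many charts $(z_\alpha,t_\alpha)$ of $L$, defined on neighborhoods of $\{|z|\leq2,\ |t|\leq1\}$, such that the sets $U_\alpha=\{|z_\alpha|<1,\ |t_\alpha|<1\}$ cover $L$. The changes of charts are of class $C^1$, $z_\beta$ is holomorphic in $z_\alpha$, and $t_\beta$ is locally a function of $t_\alpha$. Moreover
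\begin{equation}\label{norms}
\mu_\alpha=\Big|\frac{\partial z_\beta}{\partial z_\alpha}\Big|\,\mu_\beta,\qquad\nu_\alpha=\Big|\frac{dt_\beta}{dt_\alpha}\Big|\,\nu_\beta .
\end{equation}

The following lemma is analogous to the $C^r$ section theorem of \cite{HPS}, the role of the contraction being played by the submean inequality.

\begin{lemma}\label{gain}
Let $j\in\{0,1\}$ and let $m\geq0$ be an integer. Let $G_\alpha$ be continuous functions on the charts, holomorphic in $z_\alpha$, such that on the overlaps
\[
G_\alpha=h_{\alpha\beta}G_\beta+R_{\alpha\beta},\qquad
h_{\alpha\beta}=\Big(\frac{\partial z_\beta}{\partial z_\alpha}\Big)^j\Big(\frac{dt_\beta}{dt_\alpha}\Big)^m,
\]
where $h_{\alpha\beta}$ and $R_{\alpha\beta}$ are of class $C^1$. Suppose that $m\geq j$, or that the $G_\alpha$ are locally Lipschitz. Then the $G_\alpha$ are of class $C^1$.
\end{lemma}

\begin{proof}
Put $\sigma=\mu^j\nu^m$, so that $\sigma_\alpha=|h_{\alpha\beta}|\sigma_\beta$. Consider two close points with coordinates $(z,t)$, $(z,t')$ in the chart $\alpha$ and $(z_1,t_1)$, $(z_1',t_1')$ in the chart $\beta$. Since $h_{\alpha\beta}$, $R_{\alpha\beta}$ and the change of charts are $C^1$, and $\partial G_\beta/\partial z_\beta$ is continuous, we have
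\begin{equation}\label{change}
\begin{gathered}
G_\alpha(z,t')-G_\alpha(z,t)=h_{\alpha\beta}(z,t)\big(G_\beta(z_1,t_1')-G_\beta(z_1,t_1)\big)+(t'-t)S,\\
t_1'-t_1=(t'-t)T .
\end{gathered}
\end{equation}
Here $S$ and $T$ are continuous functions of $(z,t,t')$, including at $t'=t$, where $T=dt_\beta/dt_\alpha$.

\emph{Step 1. If $m\geq j$, the $G_\alpha$ are locally Lipschitz.}

For small $s\in(0,1)$, by (\ref{positivity}),
\[
(\nu^s)_{z\overline z}=s\nu^s\big((\log\nu)_{z\overline z}+s|(\log\nu)_z|^2\big)<0\quad\text{for }|z|\leq2,\ |t|\leq1 .
\]
So there is $c\in(0,1)$ such that, for $|z_0|,|t|\leq1$, the mean of $\nu^s(\cdot,t)$ on the circle $|z-z_0|=1$ is at most $(1-c)\nu^s(z_0,t)$. Set
\[
\delta_\alpha(z,t,t')=\Big(\frac{|G_\alpha(z,t')-G_\alpha(z,t)|}{\sigma_\alpha(z,t)}\Big)^s,\qquad
d_\alpha(z,t,t')=\big(\nu_\alpha(z,t)\,|t'-t|\big)^s .
\]
Since $G_\alpha$ is holomorphic in $z$ and $m\geq j$, (\ref{positivity}) shows that $\log\delta_\alpha$, hence $\delta_\alpha$, is subharmonic in $z$. For $\varepsilon>0$ let $\Lambda_\varepsilon$ be the maximum of $\delta_\alpha/(\varepsilon+d_\alpha)$ over all $\alpha$ and all $|z|,|t|,|t'|\leq1$. It suffices to bound $\Lambda_\varepsilon$ independently of $\varepsilon$.

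Suppose that $\Lambda_\varepsilon>0$ is attained at $(\alpha,z_0,t,t')$, and let $\tau=|t'-t|>0$. Let $\tau_0>0$ be a small constant independent of $\varepsilon$. If $\tau\geq\tau_0$, then $\Lambda_\varepsilon\leq C\tau_0^{-s}$. If $\tau<\tau_0$, then for each $z$ with $|z-z_0|=1$ the segment from $(z,t)$ to $(z,t')$ lies in some $U_\beta$. By (\ref{norms}), (\ref{change}) and the subadditivity of $x\mapsto x^s$, for $\tau_0$ small enough,
\[
\delta_\alpha(z,t,t')\leq\delta_\beta(z_1,t_1,t_1')+C\tau^s\leq\Lambda_\varepsilon\big(\varepsilon+(1+c)\,d_\alpha(z,t,t')\big)+C\tau^s .
\]
We take the mean on the circle. With $d=d_\alpha(z_0,t,t')$ we obtain
\[
\Lambda_\varepsilon(\varepsilon+d)=\delta_\alpha(z_0,t,t')\leq\Lambda_\varepsilon\big(\varepsilon+(1-c^2)d\big)+C\tau^s .
\]
So $\Lambda_\varepsilon\leq Cc^{-2}\nu_\alpha(z_0,t)^{-s}$, which is the required bound.

\emph{Step 2. If the $G_\alpha$ are locally Lipschitz, they are of class $C^1$.}

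For a point $p=(z_0,t_0)$ of the chart $\alpha$, let $\Sigma_\alpha(p)$ be the compact set of the limit values of
\begin{equation}\label{quotient}
\frac{G_\alpha(z,t')-G_\alpha(z,t)}{t'-t}
\end{equation}
as $(z,t,t')\to(z_0,t_0,t_0)$, $t\neq t'$. By (\ref{norms}) and (\ref{change}), the number
\[
o(p)=\frac{\operatorname{diam}\Sigma_\alpha(p)}{\sigma_\alpha(p)\nu_\alpha(p)}
\]
does not depend on $\alpha$. The function $o$ is upper semicontinuous on $L$, so it attains its maximum at a point $p=(z_0,t_0)\in U_\alpha$.

Suppose that $o(p)>0$, and choose two sequences whose limit values realize the diameter of $\Sigma_\alpha(p)$. By Montel's theorem, along subsequences the corresponding quotients (\ref{quotient}), as functions of $z$, converge to holomorphic functions $g_1,g_2$ on $\D$. We have $g_1(z),g_2(z)\in\Sigma_\alpha(z,t_0)$ for every $z$. Hence $|g_1-g_2|/(\sigma_\alpha\nu_\alpha)(\cdot,t_0)$ has the positive maximum $o(p)$ at $z_0$. But its logarithm is strictly subharmonic near $z_0$ by (\ref{positivity}), a contradiction.

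So $o=0$ and the quotient (\ref{quotient}) extends continuously to $t'=t$. Thus $\partial G_\alpha/\partial t$ exists and is continuous.
\end{proof}

\begin{proposition}\label{smooth}
Let $L$ be a compact Levi flat hypersurface of class $C^{1,1}$ in $\CP_2$. Then $L$ and its Levi foliation are of class $C^\infty$.
\end{proposition}

\begin{proof}
Suppose that the functions $\psi_\alpha$ of our charts are of class $C^k$, which is true for $k=1$. Then the changes of charts are of class $C^k$. We will prove that $\psi_\alpha\in C^{k+1}$.

The forms $dw_\alpha-\psi_{\alpha,z}\,dz_\alpha$ are $C^k$ sections over $L$ of the holomorphic cotangent bundle of $\CP_2$, and they have the same kernel. So two of them differ by a nowhere vanishing factor $J_{\alpha\beta}$ of class $C^k$, holomorphic along the leaves. By restriction to $L$ we obtain
\begin{equation}\label{J}
\psi_{\alpha,t}=J_{\alpha\beta}\,\psi_{\beta,t}\,\frac{dt_\beta}{dt_\alpha}.
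\end{equation}
The functions $\Gamma_\alpha=\psi_{\alpha,zt}/\psi_{\alpha,t}$ are of class $C^{k-1}$ and holomorphic in $z_\alpha$. The logarithmic derivative of (\ref{J}) along the leaves is
\[
\Gamma_\alpha=\frac{\partial z_\beta}{\partial z_\alpha}\,\Gamma_\beta+\frac1{J_{\alpha\beta}}\frac{\partial J_{\alpha\beta}}{\partial z_\alpha},
\]
where $\partial z_\beta/\partial z_\alpha$ and the last term are of class $C^k$. We differentiate this relation $k-1$ times with respect to $t_\alpha$. The derivatives of $\Gamma_\beta$ of order at most $k-2$ in $t_\beta$, and of any order in $z_\beta$, are of class $C^1$. So the functions $G_\alpha=\partial_t^{k-1}\Gamma_\alpha$ satisfy the relations of Lemma \ref{gain} with $j=1$, $m=k-1$. If $k\geq2$ we have $m\geq j$, and if $k=1$ the $G_\alpha$ are locally Lipschitz by Lemma \ref{charts}. Therefore $\Gamma_\alpha\in C^k$.

Set $A_\alpha(t)=\arg\psi_{\alpha,t}(0,t)$, a function of class $C^{k-1}$. As $|\psi_{\alpha,t}(0,t)|$ is constant,
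\begin{equation}\label{log}
\log\psi_{\alpha,t}(z,t)=\mathrm{const}+iA_\alpha(t)+\int_0^z\Gamma_\alpha(\zeta,t)\,d\zeta .
\end{equation}
Since $dt_\beta/dt_\alpha$ is real, by taking arguments in (\ref{J}) we see that $A_\alpha-A_\beta$ is of class $C^k$. So Lemma \ref{gain} applies, with $j=0$ and $m=k-1$, to the functions $\partial_t^{k-1}A_\alpha$, which are constant in $z$. It follows that $A_\alpha\in C^k$. By (\ref{log}), $\psi_{\alpha,t}\in C^k$, hence $\psi_\alpha\in C^{k+1}$.
\end{proof}

\subsection{Rationality of smooth CR maps}

Recall that a $C^\infty$ CR function $g$ on a $C^\infty$ real hypersurface has locally a smooth extension $\widetilde g$ such that $\overline\partial\widetilde g$ vanishes to infinite order on the hypersurface. This extension is unique up to a function vanishing to infinite order there (see \cite[Chapter 9]{Boggess}). So the holomorphic partial derivatives of $\widetilde g$ restrict to well defined smooth CR functions, which we call the derivatives of $g$. The Taylor series of $\widetilde g$ at a point $p$ of the hypersurface is a formal power series in the holomorphic coordinates, denoted by $T_pg$. On a Levi flat hypersurface, the CR functions are those which are holomorphic along the leaves.

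We will also use Kronecker's criterion, which is valid over any field: a series $\sum_{k\geq0}a_kt^k$ is rational if and only if $\det(a_{i+j})_{0\leq i,j<m}=0$ for all large $m$ (see \cite[Chapter I]{Salem}).

\begin{proposition}\label{rational}
Let $L$ be a compact Levi flat hypersurface of class $C^\infty$ in $\CP_2$ and $g:L\to\CP_1$ a CR map of class $C^\infty$. If $p\in L$ and $g(p)\neq\infty$, then in affine coordinates centered at $p$ there exist polynomials $P$ and $Q\neq0$ such that $Q\,T_pg=P$.
\end{proposition}

\begin{proof}
We regard $g$ as a CR map, homogeneous of degree $0$, on the cone $\widehat L\subset\C^3\setminus\{0\}$ over $L$. Fix $y\in\C^3$. At the points $x\in\widehat L$ where $g$ is finite, set
\[
c_k=\frac1{k!}\Big(\sum_ly_l\frac{\partial}{\partial x_l}\Big)^kg,\qquad H_m(g)=\det(c_{i+j+1})_{0\leq i,j<m}.
\]
The CR function $c_k$ is homogeneous of degree $-k$, so $H_m(g)$ is a CR function homogeneous of degree $-m^2$.

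\emph{Step 1. $H_m(1/g)=(-1)^mg^{-2m}H_m(g)$ where $g\neq0,\infty$.}

For the formal series $X(t)=\sum c_kt^k$ we have
\[
\frac{X(s)-X(t)}{s-t}=\sum_{i,j\geq0}c_{i+j+1}s^it^j .
\]
Replacing $g$ by $1/g$ replaces $X$ by $1/X$ and multiplies this expression by $-1/(X(s)X(t))$. So the matrix $(c_{i+j+1})$ changes sign and is multiplied on the left by a lower triangular matrix with diagonal entries $1/c_0$, and on the right by its transpose. This proves the formula.

\emph{Step 2. There is $m_0$, independent of $y$, such that $H_m(g)=0$ for $m\geq m_0$.}

By homogeneity and Step 1,
\[
\Phi=\frac{|H_m(g)|\,\|x\|^{m^2}}{(1+|g|^2)^m}
\]
descends to $L$ and is unchanged when $g$ is replaced by $1/g$. So it defines a continuous function on the whole of $L$. Let $\omega_2$ and $\omega_1$ be the Fubini--Study forms $\ddb\log\|\cdot\|^2$ of $\CP_2$ and $\CP_1$. Where $\Phi>0$ we have, along the leaves,
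\[
\ddb\log\Phi=\frac{m^2}2\,\omega_2-m\,g^*\omega_1 .
\]
By compactness $g^*\omega_1\leq C\omega_2$ along the leaves. For $m>2C$ the right hand side is positive, so $\Phi$ cannot have a positive maximum. Thus $\Phi=0$.

\emph{Step 3. Conclusion.}

Choose homogeneous coordinates with $p=[1:0:0]$, and take $x=(1,0,0)$, $y=(0,y_1,y_2)$. Then $c_k=c_k(y_1,y_2)$ is the homogeneous part of degree $k$ of $T_pg$. We apply Kronecker's criterion over the field $\C(y_1,y_2)$ and clear the denominators. We obtain polynomials $\widetilde P$ and $\widetilde Q\neq0$ in $(t,y_1,y_2)$ such that
\[
\widetilde Q\,\sum_kc_k(y_1,y_2)\,t^k=\widetilde P .
\]
Give degree $1$ to $y_1,y_2$ and degree $-1$ to $t$. All the terms of the series have degree $0$. So we may replace $\widetilde Q$ by one of its nonzero homogeneous components, and $\widetilde P$ by its component of the same degree $d$. Then $t^d\widetilde Q=Q(ty_1,ty_2)$ and $t^d\widetilde P=P(ty_1,ty_2)$ for some polynomials $P$ and $Q\neq0$, and $Q\,T_pg=P$.
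\end{proof}

\begin{corollary}\label{extension}
Let $L$ be a nonempty compact Levi flat hypersurface of class $C^\infty$ in $\CP_2$. There exist a holomorphic foliation $\F$ of $\CP_2$ and a nonempty compact set $K\subset L\setminus\Sing\F$ which is invariant by $\F$.
\end{corollary}

\begin{proof}
The projective lines tangent to the leaves form the image of a smooth map from the $3$-manifold $L$ to the dual plane. So there is a line $\ell_\infty$ tangent to no leaf. By intersecting the tangent lines with $\ell_\infty$ we obtain a smooth CR map $g:L\to\ell_\infty\simeq\CP_1$. In affine coordinates $(z,w)$ on $\CP_2\setminus\ell_\infty$, $g$ is the slope $dw/dz$ of the leaves. Choose these coordinates centered at a point $p_0\in L\setminus\ell_\infty$, with $g(p_0)\neq\infty$. By Proposition \ref{rational}, $Q\,T_{p_0}g=P$, and we may suppose $P,Q$ coprime. Let $\F$ be the foliation of $\CP_2$ defined in this chart by $Q\,dw-P\,dz$.

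Near any point of $L$, in suitable holomorphic coordinates $(z,w)$, the leaves of $L$ are tangent to a vector field $Z=\partial_z+\gamma\,\partial_w$, where $\gamma$ is a smooth CR function. The foliation $\F$ is given there by a holomorphic form $\theta=a\,dz+b\,dw$ with isolated zeros. Set
\[
K=\{p\in L:\ T_p(\theta(Z))=0\}.
\]
Other choices multiply $\theta(Z)$ by a nowhere vanishing smooth CR function, so $K$ is well defined. It is closed and it contains $p_0$. If $p\in K$, each derivative of $\theta(Z)$ is holomorphic on the plaque of $p$ and vanishes to infinite order at $p$, so it vanishes on this plaque. Hence $K$ is a union of leaves of $L$.

At a point $p\in K$ we have $a=-b\,T_p\gamma$. So $b$ divides $a$ in the ring of formal power series, and therefore, by faithful flatness, in the ring of convergent power series. If $b(p)=0$, then $\theta$ would vanish on a curve through $p$. So $b(p)\neq0$ and $p\notin\Sing\F$. Since $\theta(Z)=0$ on $K$, the plaques of $L$ contained in $K$ are open subsets of leaves of $\F$. Thus $K$ meets each leaf of $\F$ in an open and closed subset, i.e.\ $K$ is invariant.
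\end{proof}

\subsection{Non existence of Levi flat hypersurfaces in $\CP_n$, $n\geq2$}

\begin{theorem}\label{main}
There are no compact Levi flat hypersurfaces of class $C^{1,1}$ in $\CP_n$, $n\geq2$.
\end{theorem}

\begin{proof}
Suppose that $L$ is such a hypersurface. If $n=2$, then $L$ is of class $C^\infty$ by Proposition \ref{smooth}, and Corollary \ref{extension} contradicts Corollary \ref{minimal}.

Let $n\geq3$. By Lemma \ref{charts}, the hyperplanes tangent to the leaves form the image of a $C^1$ map from $L$, of real dimension $2n-1$, to the dual projective space, of real dimension $2n$. So there is a hyperplane $H$ transverse to all the leaves. It meets $L$: otherwise the squared norm of $\C^n=\CP_n\setminus H$, which is strictly plurisubharmonic along the leaves, would attain a maximum on $L$. By the implicit function theorem, $L\cap H$ is a compact Levi flat hypersurface of class $C^{1,1}$ in $H\simeq\CP_{n-1}$, and we conclude by induction on $n$.
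\end{proof}

\begin{remark}
The $C^{1,1}$ hypothesis is used only to start the induction in Proposition \ref{smooth}. Our arguments do not decide whether $\CP_2$ contains a Levi flat hypersurface which is merely of class $C^1$, or a nontrivial compact lamination by Riemann surfaces which is not tangent to a holomorphic foliation.
\end{remark}

\end{document}
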